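\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
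\newcommand{\cU}{\mathcal U}
\newcommand{\hR}{\widehat R}

\begin{document}

\title{Lyubeznik's finiteness conjecture holds for all unramified regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local cohomology modules of a regular Noetherian ring have finitely many associated primes whenever the ring contains a field or, more generally, is locally unramified. The same holds for all Lyubeznik functors. We assume neither excellence, nor finite dimension, nor $F$-finiteness. By an example of Ma, unramifiedness cannot be dropped. The main new tool is a generic excellence theorem for arbitrary regular $\QQ$-algebras.
\end{abstract}

\maketitle

\section{Introduction}

Differential operators give strong finiteness theorems over a power series ring. To obtain such theorems over a regular ring that is not local, one has to control infinitely many completions at once. Narv\'aez-Macarro \cite{Na} did this for $k[[X_1,\dots,X_n]]\otimes_kk(t)$ in characteristic zero, by showing that one set of derivations cuts out a coefficient field at every maximal ideal. Fern\'andez-Lebr\'on and Narv\'aez-Macarro \cite{FN} proved the analogue in characteristic $p$. In characteristic zero, such uniform coefficient fields underlie the Bernstein--Sato theory of \cite{MN} and its applications to local cohomology \cite{NB}.

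A general regular ring has no such structure. The central question about what survives is Lyubeznik's conjecture \cite[Remark 3.7]{L93}, stated for local rings by Huneke \cite{Hu}:
\begin{quote}
\emph{If $R$ is a regular Noetherian ring, then every $H^i_I(R)$ has finitely many associated primes. More generally, so does $\cT(R)$ for every Lyubeznik functor $\cT$.}
\end{quote}
A \emph{Lyubeznik functor} is a finite composition of functors of two kinds: the functors $H^i_Y$ with $Y\subset\Spec R$ locally closed, and the kernels, images and cokernels of the arrows in the sequences
\[
\cdots\to H^i_{Y'}\to H^i_Y\to H^i_{Y\setminus Y'}\to\cdots\qquad(Y'\text{ closed in }Y).
\]
A regular local ring $(A,\fm)$ is \emph{unramified} if it contains a field, or if its residue characteristic $p$ does not lie in $\fm^2$.

\subsection*{Previous results}
The conjecture holds in characteristic $p$ \cite{HS,L97}. In equal characteristic zero it holds for local rings, for algebras of finite type over a field \cite{L93}, and for rings with enough derivations \cite{NB}. It holds for unramified local rings of mixed characteristic \cite{L00}. For the modules $H^i_I(R)$ it holds for smooth $\ZZ$-algebras \cite{BBLSZ}.

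The strongest previous result is due to Murayama \cite{Mu}. He treats $H^i_I(R)$ when $R$ is \emph{excellent, of finite dimension}, and every $R/pR$ is regular and \emph{$F$-finite}. (He also gives a version over Dedekind bases, which we do not consider.) He treats $\cT(R)$ when $R$ is an excellent regular $\QQ$-algebra of finite dimension. According to the survey in \cite{Mu}, the only non-local case of mixed characteristic known for more general functors is iterated local cohomology over $\ZZ[x_1,\dots,x_n]$ \cite{HNPW}. In the other direction, Ma \cite{Ma} recently showed that the conjecture is false for ramified regular local rings.

\subsection*{New results}
We prove the conjecture with unramifiedness as the only hypothesis.

\begin{mainthm}\label{A}
Let $R$ be any Noetherian ring and $\cT$ a Lyubeznik functor. Then $\cT(R)$ has only finitely many associated primes $Q$ for which $R_Q$ is an unramified regular local ring.

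In particular, $\Ass\cT(R)$ is finite if $R$ is regular and $R/pR$ is regular (or zero) for every prime number $p$. This includes every regular ring containing $\QQ$.
\end{mainthm}

This completes the equal characteristic case of the conjecture. For general $\cT$ it is new even for smooth $\ZZ$-algebras. It also shows that in any counterexample, all but finitely many of the associated primes lie in the ramified locus.

The extra hypotheses in \cite{Mu} ensure that certain perverse sheaves and $F$-modules have finite length. Our proof is independent of \cite{Mu} and uses no global finite length statement. In characteristic zero it rests on the following theorem, which takes the place of uniform coefficient fields.

\begin{mainthm}[Generic excellence]\label{B}
Let $R$ be a Noetherian $\QQ$-algebra and $P$ a prime such that $R_P$ is regular. For $s\notin P$, let $R\{s\}$ be the $P$-adic completion of $R[1/s]$. Then
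\[
R^\natural=\varinjlim_{s\notin P}R\{s\}
\]
is an excellent regular local ring.
\end{mainthm}

Neither $R_P$ nor $R/P$ is assumed excellent. The advantage of $R^\natural$ over the completion of $R_P$ is that finitely many data over $R^\natural$ are defined over one $R\{s\}$, and that ring sees all primes in a nonempty open subset of $V(P)$.

The method also controls the Bass numbers $\mu^i(Q,-)$ uniformly.

\begin{mainthm}\label{C}
Let $R$ be a regular Noetherian $\QQ$-algebra and $\cT$ a Lyubeznik functor. Then $\Spec R$ is a finite union of locally closed sets on each of which all the functions $Q\mapsto\mu^{\hgt Q-j}(Q,\cT(R))$, $j\ge0$, are constant and finite. In particular, the Bass numbers of $\cT(R)$ have a common bound.
\end{mainthm}

Section \ref{s:exc} proves Theorem \ref{B}. Section \ref{s:zero} proves Theorem \ref{C} and the part of Theorem \ref{A} in residue characteristic zero. Section \ref{s:p}, which is independent of these two sections, treats positive residue characteristic.

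\section{Two reductions}

\begin{lemma}\label{noeth}
Let $\Sigma$ be an infinite set of primes of a Noetherian ring. There is a prime $P$ in the closure of $\Sigma$ such that $\Sigma\cap V(P)\cap D(s)$ is infinite for every $s\notin P$.
\end{lemma}

\begin{proof}
Take a minimal closed set containing infinitely many elements of $\Sigma$. It is irreducible, and its generic point has the required property.
\end{proof}

A \emph{cube} $X$ is a functor $S\mapsto X_S$ from the poset of subsets of $\{1,\dots,r\}$ to abelian groups. The \emph{finite constructions} are the functors $\Psi$ from cubes to abelian groups obtained from the evaluations $X\mapsto X_S$ by repeatedly taking finite direct sums, and kernels and cokernels of natural transformations.

Such a $\Psi$ is additive. So a ring acting on $X$ acts on $\Psi(X)$, and natural transformations respect this action. By induction, $\Psi$ commutes with filtered colimits and flat base change, and is a subquotient of a finite sum of evaluations.

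For $f_1,\dots,f_r\in R$ put $f_S=\prod_{i\in S}f_i$. The \emph{\v Cech cube} is $\cC(R)_S=R_{f_S}$. The \emph{Koszul cube} is $\cK(R)_S=R$, where the map for $S\subset S'$ is multiplication by $f_{S'\setminus S}$. There is a map $\cK(R)\to\cC(R)$ given by $1\mapsto1/f_S$.

\begin{lemma}\label{cube}
For each Lyubeznik functor $\cT$ there are $f_1,\dots,f_r\in R$ and a finite construction $\Psi$ with $\cT(R)\cong\Psi(\cC(R))$.
\end{lemma}

\begin{proof}
For a finite sequence $a$ in $R$, let $C(a)$ be the extended \v Cech complex, and let $C^+(a)$ be the \v Cech complex of the covering of $\Spec R\setminus V(a)$ by the $D(a_i)$. If $Y=V(a)\setminus V(b)$, then $H^i_Y(M)$ is the cohomology of $C(a)\otimes C^+(b)\otimes M$. The long exact sequence for $Y'=Y\cap V(c)$ comes from tensoring this complex with
\[
0\to C^+(c)[-1]\to C(c)\to R\to0.
\]
So each factor of $\cT$ is a finite construction applied to a cube of localizations of $M$. Finite constructions commute with localization. Hence we can compose the factors by concatenating the sequences of elements used.
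\end{proof}

From now on we work with $M=\Psi(\cC(R))$.

\section{Generic excellence}\label{s:exc}

A \emph{pair} $(R,P)$ consists of a Noetherian $\QQ$-algebra and a prime with $R_P$ regular. Write $(\hR,\fm)$ for the completion of $R_P$.

The ring $R\{s\}$ is Noetherian and flat over $R$, and $R\{s\}/P^nR\{s\}=(R/P^n)[1/s]$. Thus $(R\{s\},PR\{s\})$ is a pair with the same $\hR$ and the same $R^\natural$. An element of $R\{s\}$ outside $PR\{s\}$ becomes a unit in some $R\{ss'\}$. So $R^\natural$ is local with maximal ideal $PR^\natural$, and $R^\natural\to\hR$ is faithfully flat. It follows that $R^\natural$ is Noetherian and regular, with completion $\hR$.

We say that an ideal of $\hR$ \emph{descends} if it is extended from $R^\natural$. To \emph{shrink} $R$ means to invert one element outside $P$, which does not change $R^\natural$. We will show that the components of singular loci descend. We first treat smooth curves, where a rigidity property of weighted coordinates lets us run Newton's method without introducing new denominators.

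\subsection{Weights}
Let $\Bbbk$ be a field, or a power series ring $L[[t]]$ over a field. Given coordinates $x_1,\dots,x_m$ of $\Bbbk[[x]]$ and positive rational weights $w_i$, let $\fF^\lambda$ be the ideal generated by the monomials $x^\alpha$ with $w\cdot\alpha\ge\lambda$. A derivation $\sum h_i\partial_i$ preserves this filtration if and only if $h_i\in\fF^{w_i}$ for all $i$.

Call a coordinate system \emph{adapted} if, with the same weights, it defines the same filtration. A coordinate system $x'$ with $x_i'-x_i\in\fF^{w_i}$ is adapted. Indeed, the new ideals are contained in the old ones, and the quotients are $\Bbbk$-free of the same finite rank.

The construction in the next lemma is modelled on the weighted centers of Abramovich--Temkin--W\l odarczyk \cite{ATW} and McQuillan \cite{McQ}.

\begin{lemma}\label{weights}
Let $k$ be a field of characteristic zero. Let $I\subset k[[y_1,\dots,y_m]]$ be an ideal such that $\Sing(k[[y]]/I)$ consists exactly of the closed point. There are coordinates $x_i$ and weights $w_i>0$ such that $I\subset\fF^1$, and such that every derivation $\delta=\sum h_i\partial_i$ with $\delta(I)\subset\fF^1$ preserves the filtration.
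\end{lemma}

\begin{proof}
By induction on $j\le m$ we construct coordinates $x$, weights $1=w_0\ge w_1\ge\dots\ge w_j>0$, elements $g_i\in I$ and multi-indices $\alpha_i$ ($1\le i\le j$) such that:
\begin{enumerate}
\item[(a)] every monomial occurring in an element of $I$ has weight at least $1$ for the weights $(w_1,\dots,w_j,w_j,\dots,w_j)$;
\item[(b)] $\alpha_i$ is supported in $\{1,\dots,i\}$, has weight $1-w_i$, and
\[
\partial^{\alpha_i}g_i\equiv(\text{unit})\,x_i\pmod{(x_1,\dots,x_{i-1})}.
\]
\end{enumerate}
The case $j=0$ is trivial. Let $j<m$, and put $x'=(x_1,\dots,x_j)$ and $x''=(x_{j+1},\dots,x_m)$.

We claim that some monomial $x'^\beta x''^\gamma$ with $w\cdot\beta<1$ occurs in an element of $I$. Suppose not. Let $a$ be the number of weights among $w_1,\dots,w_j$ equal to $1$, and let $\fq=(x')$. For $i\le a$ we have $\alpha_i=0$, so (b) and our supposition give
\[
(x_1,\dots,x_a)\subset I\subset(x_1,\dots,x_a)+\fq^2.
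\]
Since $\fq$ is not maximal, $(k[[x]]/I)_\fq$ is regular. Its embedding dimension is $j-a$, which forces $I=(x_1,\dots,x_a)$. Then the closed point is not singular, a contradiction.

Among these monomials choose one, occurring in $g_{j+1}\in I$, that maximizes
\[
w_{j+1}:=(1-w\cdot\beta)/|\gamma|.
\]
The maximum exists because there are only finitely many $\beta$. By (a) we have $\gamma\neq0$ and $w_{j+1}\le w_j$. Now (a) holds for $j+1$. Coordinate changes among the $x''$ preserve it, and they preserve (b) for $i\le j$.

After a linear change of $x''$ we may assume $x''^\gamma=x_{j+1}^b$. Put $\alpha_{j+1}=(\beta,b-1,0,\dots,0)$. The restriction of $\partial^{\alpha_{j+1}}g_{j+1}$ to $x'=0$ is a unit times $x_{j+1}-q(x_{j+2},\dots,x_m)$, with $q(0)=0$. Replace $x_{j+1}$ by $x_{j+1}-q$. This does not change $\partial_1,\dots,\partial_{j+1}$, and the induction is complete.

Suppose that $\delta(I)\subset\fF^1$ but $\delta$ does not preserve the filtration. Its lowest homogeneous component $\delta_0=\sum\bar h_i\partial_i$ then has negative weight, and $\delta_0$ kills the weight one part $\bar g$ of each $g\in I$. The polynomial $\bar h_i$ has weight less than $w_i$, so it involves only $x_{i+1},\dots,x_m$.

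Let $i$ be minimal with $\bar h_i\ne0$. Then $\delta_0$ commutes with $\partial_1,\dots,\partial_i$, so it kills $\partial^{\alpha_i}\bar g_i$. By (b), the latter is a linear form in $x_1,\dots,x_i$ in which $x_i$ occurs. Hence $\bar h_i=0$, a contradiction.
\end{proof}

\subsection{Smooth curves}

\begin{lemma}\label{newton}
Let $(R,P)$ be a pair with $\hR=L[[t,x_1,\dots,x_m]]$ and $t\in R$. Give the $x_i$ positive weights, and take $\Bbbk=L[[t]]$. Let $g=(g_1,\dots,g_l)$ be elements of $R$ with images in $\fF^1$. Suppose that every $\delta=\sum h_i\partial_i$ with $\delta(g_1),\dots,\delta(g_l)\in\fF^1$ preserves the filtration. Then the ideal $(x_1,\dots,x_m)$ descends.
\end{lemma}

\begin{proof}
Congruences between vectors are read componentwise. Let $\Theta\cong\bigoplus_i\hR/\fF^{w_i}$ be the module of continuous $L[[t]]$-derivations of $\hR$ modulo those preserving the filtration. The map $\Theta\to(\hR/\fF^1)^l$, $\delta\mapsto\delta(g)$, is an injection of finite free $L[[t]]$-modules. So there is $c\ge1$ such that, in every adapted coordinate system,
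\begin{equation}\label{rigid}
\sum_ih_i\partial_ig\equiv0\pmod{\fF^1+(t^c)}
\quad\Longrightarrow\quad h_i\in\fF^{w_i}+(t)\text{ for all }i.
\end{equation}

Call a vector of polynomials in $m$ variables over $R$ \emph{admissible} if all its monomials have weight at least $1$. For $X\in R^m$, let $\fF^1(X)\subset R$ be the ideal generated by the $X^\alpha$ of weight at least $1$. An \emph{$n$-approximation} consists of $X\in R^m$, an admissible vector $G$, and adapted coordinates $x$, such that
\[
g\equiv G(X)\pmod{t^nR},\qquad x\equiv X\pmod{t^n\hR}.
\]

After shrinking $R$, a $c$-approximation exists. To see this, choose $X_i\in R_P$ so close to $x_i$ that $X_i-x_i\in(t^c)+(\fF^{w_i}\cap(x)^2)$, and absorb the second summand into $x_i$. Then $G$ exists over $R_P$ by faithful flatness.

Let $G'$ be the Jacobian matrix of $G$, and put
\[
E=R^l\big/\big(G'(X)R^m+(\fF^1(X)+(t^c))R^l\big).
\]
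Shrink $R$ once more so that $E\to E_P$ is injective. Then $E\to E\otimes_R\hR$ is injective. We do not shrink $R$ again. The changes to $X$ and $G$ below are multiples of $t^c$, so they do not change $E$.

Given an $n$-approximation with $n\ge c$, write $x=X+t^nh$ and $g=G(X)+t^nb$, with $h\in\hR^m$ and $b\in R^l$. Both $g$ and $G(x)$ vanish modulo $\fF^1$, and $t$ is a nonzerodivisor on $\hR/\fF^1$. Taylor's formula therefore gives
\[
b\equiv G'(X)h\pmod{\fF^1+(t^n)}.
\]
Since $\fF^1+(t^c)=\fF^1(X)\hR+(t^c)$, the class of $b$ vanishes in $E\otimes\hR$, and hence in $E$. So there are $h'\in R^m$ and an admissible $H$ with
\[
b\equiv G'(X)h'+H(X)\pmod{t^cR}.
\]

The matrix $(\partial_ig_j)$ is congruent to $G'(X)$ modulo $\fF^1+(t^c)$, because differentiating the coefficients of $G(x)$ contributes only elements of $\fF^1$. By \eqref{rigid}, $h'_i-h_i\equiv v_i\pmod t$ for some $v_i\in\fF^{w_i}$. Then
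\[
X+t^nh',\qquad G+t^nH,\qquad x+t^nv
\]
form an $(n+1)$-approximation, again by Taylor's formula.

The successive vectors $X$ converge to some $X^\infty\in R\{1\}^m$. All adapted coordinate systems generate the same ideal $(x)$. So $(X^\infty)\hR+(t^n)=(x)+(t^n)$ for all $n$, and $(X^\infty)\hR=(x)$.
\end{proof}

\begin{lemma}\label{arc}
Let $(R,P)$ be a pair with $\hR=L[[t,y_1,\dots,y_m]]$ and $t\in R$. Let $I\subset R$ be an ideal such that $(y)$ is a minimal prime of $\Sing(\hR/I\hR)$. Then there is an $R$-subalgebra $O\subset\hR/(y)=L[[t]]$ such that, for all $n$, we have $O\cap t^nL[[t]]=t^nO$ and $O/t^nO$ is a finitely generated $R$-algebra.
\end{lemma}

\begin{proof}
Since $\hR$ is excellent, $I$ defines an isolated singularity in the completion $L((t))[[y]]$ of $\hR_{(y)}$. Apply Lemma \ref{weights} there. After truncating the $x_i$ at high order and multiplying them by powers of $t$, we may assume $x_i\in L[[t]][y]$. After an invertible $L[[t]]$-linear change of $y$, the linear part of $x$ is $U\operatorname{diag}(t^{b_i})\,y$ with $U\in\mathrm{GL}_m(L[[t]])$.

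Fix $N>2\max b_i$ and put $n_i=N-b_i\ge1$. After shrinking $R$, choose $Y_i\in R$ with $Y_i\equiv y_i\pmod{\fm^{N+1}}$. Set
\[
R_1=R[Y_1',\dots,Y_m']/(t^{n_i}Y_i'-Y_i),\qquad P_1=(P,Y').
\]
This is a pair with $\hR_1=L[[t,Y']]$ and $\fm\hR_1=t\hR_1$. Hence $y_i=t^{n_i}y_i'$ in $\hR_1$, with $y_i'\equiv Y_i'\pmod t$. Since $n_i+n_j>N$, we get $x=t^Nx'$ with $x'\equiv Uy'\pmod t$ and $x_i'\in(y')$. Thus $\hR_1=L[[t,x']]$ and $(x')=(y')$.

The filtration defined by $x'$ on $\hR_1$ is induced by the filtration on $L((t))[[x']]=L((t))[[y]]$. So Lemma \ref{newton} applies to $(R_1,P_1)$ and generators of $I$. It gives $s$ and an ideal $\fb\subset R_1\{s\}$ with $\fb\hR_1=(y')$. By faithful flatness $\fb$ and $t$ generate the maximal ideal of $R_1^\natural$. Replacing $s$ by a multiple, we may therefore assume $\fb+(t)=P_1R_1\{s\}$.

Let $O$ be the image of $R_1\{s\}$ in $\hR_1/(y')=L[[t]]$. The composite
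\[
(R_1/P_1)[1/s]\twoheadrightarrow O/tO\to L
\]
is injective. So $O/tO$ is a finitely generated $R$-algebra and embeds in $L$. Both assertions now follow by induction on $n$.
\end{proof}

\subsection{Components of any dimension}
We use the filtration from the proof of generic freeness \cite{HR}.

\begin{lemma}\label{generic}
Let $O$ be a finitely generated algebra over a Noetherian ring $R$, and let $u$ be a finite sequence in $O$. Let $U_n\subset O$ be the $R$-span of the monomials in $u$ of degree at most $n$. Then $\bigcup_n\Ass_R(O/U_n)$ is finite.
\end{lemma}

\begin{proof}
A finite module over a Noetherian $R$-algebra has finitely many associated primes over $R$, by a prime filtration. This applies to $\bigoplus_jU_j/U_{j-1}$, so it suffices to treat $O/R[u]$. Adjoining generators one at a time, it suffices to treat $T[v]/T$, where $T\subset O$ is a finitely generated subalgebra. Filter $T[v]$ by degree in $v$. The associated graded module is cyclic over a polynomial ring over $T$, so the same observation applies.
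\end{proof}

\begin{proposition}\label{descent}
Let $(R,P)$ be a pair and $I\subset R$ an ideal. Every minimal prime $J\subset\hR$ of $\Sing(\hR/I\hR)$ descends.
\end{proposition}

\begin{proof}
Put $Z=\hR/J$ and $e=\dim Z$. We may assume $e\ge1$. Write $\hR=K[[z_1,\dots,z_d]]$, where $z_i\in P$ and $z_1,\dots,z_e$ is a system of parameters of $Z$. Then $Z$ is finite over its subring $T=K[[z_1,\dots,z_e]]$. Put $\fa=(z_1,\dots,z_e)R$.

\smallskip\noindent\emph{Step 1: generic arcs.}
Let $u=(u_2,\dots,u_e)$ be indeterminates. The substitution $z_i=u_iz_1$ is an embedding $T\to K(u)[[z_1]]$ that preserves the order of a power series. By Puiseux's theorem, there are a finite extension $L/K(u)$ and an integer $k\ge1$ such that $\Frac Z$ splits over $L((t))$, where $t^k=z_1$. Each of the resulting $[\Frac Z:\Frac T]$ embeddings $\sigma$ maps $Z$ into $L[[t]]$. Let
\[
\rho:\hR\to V=\prod_\sigma L[[t]]
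\]
be their product. Its kernel is $J$. We claim that there is $c$ with
\begin{equation}\label{chev}
\rho^{-1}(z_1^nV)\subset J+\fa^{n-c}\hR\qquad(n\ge c).
\end{equation}
Let $b_1,\dots,b_N$ generate $Z$ as a $T$-module. The map $Z\to T^N$, $a\mapsto(\Tr(ab_j))_j$, is $T$-linear and injective. If every $\sigma(a)$ is divisible by $z_1^n$, then $\Tr(ab_j)=\sum_\sigma\sigma(ab_j)$ has order at least $n$ in $T$. So \eqref{chev} follows from the Artin--Rees lemma.

\smallskip\noindent\emph{Step 2: each arc satisfies Lemma \ref{arc}.}
Choose $s_0\in R[u]\setminus PR[u]$ and a monic polynomial $q(\theta)$ over $R[u,1/s_0]$ lifting the minimal polynomial of a primitive element of $L/K(u)$. Put
\[
R_1=R[u,1/s_0,\theta,t]\big/\big(q(\theta),\ z_1-t^k,\ z_i-u_it^k\ (2\le i\le e)\big).
\]
Let $P_1$ be the kernel of the natural map $R_1\to L$ that kills $P$ and $t$. Then $(R_1,P_1)$ is a pair with $\hR_1=L[[t,z_{e+1},\dots,z_d]]$.

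The ring $\hR_1$ is the completion of a local ring of the excellent ring $\hR\otimes_RR_1$. After inverting $t$, that local ring is a localization of an \'etale $\hR$-algebra. Hence $\hR\to\hR_1[1/t]$ is a regular homomorphism. So, away from $t=0$, the set $\Sing(\hR_1/I\hR_1)$ is the preimage of $\Sing(\hR/I\hR)$.

For each $\sigma$, the prime $\fp_\sigma=(z_i-\sigma(z_i):i>e)$ of $\hR_1$ lies over $J$ and does not contain $t$. It is therefore a singular point of $\hR_1/I\hR_1$. It is minimal among these. Indeed, a smaller singular prime would also lie over $J$, whereas $\dim\hR_1/J\hR_1\le1$ because $\hR_1/(J,t)$ is Artinian.

Apply Lemma \ref{arc} to each $\fp_\sigma$ and take the product. We obtain an $R[u]$-subalgebra $O\subset V$ such that $O\cap z_1^nV=z_1^nO$ for all $n$, and $\overline O=O/z_1^{c+1}O$ is a finitely generated $R$-algebra.

\smallskip\noindent\emph{Step 3: descent.}
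Define $U_n\subset\overline O$ as in Lemma \ref{generic}. By that lemma we may shrink $R$, and localize $O$ accordingly, so that every element of $R\setminus P$ is a nonzerodivisor on every $\overline O/U_n$. Note that $U_n$ is the image in $\overline O$ of $z_1^{-n}\rho(\fa^n)$.

Let $a\in R$ satisfy $\rho(a)\in z_1^nV$, where $n\ge c$. By \eqref{chev} and the density of $R_P$ in $\hR$, there are $s\notin P$ and $b\in\fa^{n-c}$ with $\rho(sa-b)\in z_1^{n+1}V$. Thus $s$ kills the class of $z_1^{c-n}\rho(a)$ in $\overline O/U_{n-c}$, and so this class is zero. In other words, there is $b'\in\fa^{n-c}$ with $\rho(a-b')\in z_1^{n+1}V$. Iterating, we obtain
\[
a_\infty\in R\{1\}\quad\text{with}\quad\rho(a_\infty)=0,\qquad a_\infty\equiv a\pmod{P^{n-c}R\{1\}}.
\]

Finally, let $j\in J$ and $n\ge c$. Choose $a\in R$ and $s\notin P$ with $j-a/s\in\fm^{kn}$. Then $\rho(a)\in z_1^nV$, so $j\in a_\infty\hR+\fm^{n-c}$. Writing $J_0$ for the contraction of $J$ to $R\{1\}$, we get $J\subset J_0\hR+\fm^{n-c}$ for all $n$. Hence $J=J_0\hR$.
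\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
A regular local $\QQ$-algebra is excellent as soon as its formal fibres are regular. Let $\fp$ be a prime of $R^\natural$. It is extended from some $R\{s\}$, so Proposition \ref{descent} applies to $\hR/\fp\hR$. If the formal fibre over $\fp$ were singular, some minimal prime $J$ of $\Sing(\hR/\fp\hR)$ would lie over $\fp$. Since $J$ descends, $J=\fp\hR$. But then $(\hR/\fp\hR)_J$ is a field, a contradiction.
\end{proof}

\section{Residue characteristic zero}\label{s:zero}

We use the following standard results.

\begin{enumerate}
\item[(P)] A regular Noetherian $\QQ$-algebra is a filtered colimit of smooth $\QQ$-algebras \cite{Po}.
\item[(H)] Let $A$ be an excellent regular local $\QQ$-algebra and $0\ne f\in A$. There is a projective birational morphism $X'\to\Spec A$, which is an isomorphism over $D(f)$, such that $X'$ is regular and the divisor of $f$ on $X'$ has simple normal crossings support \cite{Hi,Te}.
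\item[(K1)] Let $\pi:Y'\to Y$ be a projective morphism of smooth complex varieties and $N$ a coherent $D_{Y'}$-module. If $(y,\xi)$ lies in the characteristic variety of a cohomology module of $\pi_+N$, then $(y',\pi^*\xi)\in\Ch(N)$ for some $y'$ over $y$ \cite{Ka}, \cite[\S2.5]{HTT}.
\item[(K2)] The derived restriction of a coherent $D$-module to a non-characteristic smooth subvariety is concentrated in degree zero \cite[Theorem 2.4.6]{HTT}.
\end{enumerate}

Let $Y=\Spec B$ be smooth and connected over $\QQ$, and let $0\ne f\in B$. Let $\Lambda\subset T^*Y$ be the characteristic variety of the holonomic $D_B$-module $B_f$, and put
\[
\delta(y)=\dim\Lambda_y\qquad(y\in Y).
\]
Since $\Lambda$ is a closed cone containing the zero section, $\delta$ is upper semicontinuous. Let $\mathcal H_f$ be the abelian category of $D_B$-subquotients of finite direct sums of copies of $B_f$.

\begin{lemma}\label{tor}
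Let $S$ be a regular Noetherian $B$-algebra such that $\delta(\fq\cap B)\le\hgt\fq$ for all $\fq\in\Spec S$. Let $N\in\mathcal H_f$. Then $\Tor_j^B(S,N)=0$ for $j>0$, and every $\fq\in\Ass_S(S\otimes_BN)$ satisfies $\delta(\fq\cap B)=\hgt\fq$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{torbound}
\Tor_j^B(k(y),N)=0\qquad\text{for }j>\delta(y).
\end{equation}
Embed $k(y)$ in $\CC$ and extend scalars, so that $y$ becomes a closed point of a complex variety. Choose a linear subspace of $T_y^*Y$ of codimension $\delta(y)$ that meets $\Lambda_y$ only in $0$. It is the conormal space of a smooth locally closed subvariety of dimension $\delta(y)$ through $y$. Near $y$ this subvariety is non-characteristic for $N$, because $\Ch(N)\subset\Lambda$. Its local ring at $y$ has global dimension $\delta(y)$, so \eqref{torbound} follows from (K2).

The complex $S\otimes^{\mathbf L}_BN$ is bounded, and we may assume it is nonzero. Let $j$ be maximal with $H=\Tor_j^B(S,N)\ne0$. Take $\fq\in\Ass H$, and put $h=\hgt\fq$ and $y=\fq\cap B$. The Koszul resolution of $k(\fq)$ over $S_\fq$ gives
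\[
k(\fq)\otimes_{k(y)}\Tor^B_{h+j}(k(y),N)\cong\operatorname{Hom}_{S_\fq}(k(\fq),H_\fq)\ne0.
\]
Hence $h+j\le\delta(y)\le h$, which proves both assertions.
\end{proof}

Popescu's theorem is also used in \cite{Mu}. We combine it with resolution of singularities to find a single smooth model satisfying the hypothesis of Lemma \ref{tor}.

\begin{proposition}\label{model}
Let $A$ be an excellent regular local $\QQ$-algebra and $f_1,\dots,f_r\in A$ nonzero elements. There are a smooth $\QQ$-domain $B$, a map $B\to A$, and lifts of the $f_i$ to $B$, such that the function $\delta$ attached to $f=\prod f_i\in B$ satisfies
\[
\delta(\fq\cap B)\le\hgt\fq\qquad\text{for all }\fq\in\Spec A.
\]
\end{proposition}

\begin{proof}
All differentials are taken over $\QQ$. For a local $\QQ$-algebra $(S,\mathfrak n,\kappa)$, the sequence
\begin{equation}\label{conormal}
0\to\mathfrak n/\mathfrak n^2\to\Omega_S\otimes\kappa\to\Omega_\kappa\to0
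\end{equation}
is exact, because $\kappa$ is formally smooth over $\QQ$.

Put $X=\Spec A$ and take $X'\subset\PP^N_X$ as in (H). Cover $X'$ by finitely many affine opens of $\PP^N_X$, each carrying functions $\phi_i,\psi_j$ with these two properties:
\begin{enumerate}
\item[(i)] On this open set $X'$ is the subscheme $\phi=0$, and on it $f$ is a unit times a product of positive powers of the $\psi_j$.
\item[(ii)] At each point $x'$ of this subscheme, the $d\phi_i$ and those $d\psi_j$ with $\psi_j(x')=0$ are linearly independent in $\Omega_{\PP^N_X}\otimes k(x')$.
\end{enumerate}
Property (ii) follows from \eqref{conormal}, since the functions involved can be chosen to form part of a regular system of parameters.

By (P) and the limit theorems of \cite[\S8]{EGA}, these data descend to a smooth affine $\QQ$-scheme $Y$ with a map $g:X\to Y$. We obtain a closed subscheme $Y'\subset\PP^N_Y$ with $Y'\times_YX=X'$, and charts covering $Y'$ that satisfy (i). The projection $\pi:Y'\to Y$ is an isomorphism over $D(f)$.

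The set of points of $Y'$ at which the analogue of (ii) holds in some chart is open. It contains the image of $X'$, since vectors with independent images are independent. The image under $\pi$ of its complement is thus closed and disjoint from $g(X)$. As $X$ is local, we may replace $Y$ by a connected affine open $\Spec B$ that contains $g(X)$ and avoids this closed set. After shrinking the charts, (ii) holds everywhere on $Y'$. So $Y'$ is smooth, and $f$ defines a normal crossings divisor $E$ on it.

We have $\pi_+\mathcal O_{Y'}(*E)=\mathcal O_Y[1/f]$. The characteristic variety of $\mathcal O_{Y'}(*E)$ is the union of the conormal bundles of the strata of $(Y',E)$. So (K1) says that for each geometric point $(y,\xi)$ of $\Lambda$ there is a point $y'$ over $y$ such that
\begin{equation}\label{xi}
\xi=\sum_ia_i\,d\phi_i+\sum_{\psi_j(y')=0}b_j\,d\psi_j
\end{equation}
in the cotangent space of $\PP^N_Y$ at $y'$. This is an inclusion between constructible sets defined over $\QQ$. It therefore holds over every algebraically closed field of characteristic zero.

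Now let $x\in X$, let $k$ be an algebraic closure of $k(x)$, and let $y\in Y(k)$ be the image of $x$. Consider the linear map
\[
g^*:\Omega_Y\otimes k\to\Omega_X\otimes k.
\]
Given $\xi\in\Lambda_y(k)$, choose $y'$ as in \eqref{xi}, and put $x'=(y',x)\in X'(k)$. We make two observations.

First, if $g^*\xi=0$, then (ii) at $x'$ shows that all $a_i$ and $b_j$ vanish, so $\xi=0$.

Second, the functions occurring in \eqref{xi} vanish at $x'$. Hence $g^*\xi$ maps to zero in $\Omega_k=\Omega_{k(x)}\otimes k$. By \eqref{conormal}, $g^*\xi$ lies in the subspace $W=(\fm_x/\fm_x^2)\otimes k$.

Thus $\Lambda_y$ is a closed cone in the vector space $(g^*)^{-1}(W)$. It meets only in $0$ the subspace $\ker g^*$, whose codimension there is at most $\dim W$. Hence $\dim\Lambda_y\le\dim W=\dim\mathcal O_{X,x}$.
\end{proof}

\begin{proposition}\label{zero}
Let $(R,P)$ be a pair and $M=\Psi(\cC(R))$. There is a nonempty open subset of $V(P)$ that contains no prime $Q\ne P$ with $R_Q$ regular and $Q\in\Ass M$.
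\end{proposition}

\begin{proof}
By Theorem \ref{B}, Proposition \ref{model} applies to $R^\natural$ and those $f_i$ that are nonzero in $R^\natural$. Lift the other $f_i$ to $0\in B$. Since $B$ is finitely presented, $B\to R^\natural$ factors through some $R'=R\{s\}$, with the lifts mapping to the $f_i$.

For $0\le h\le\dim B$, let $\fb_h\subset B$ be the ideal of the closed set $\{\delta\ge h\}$. Let $\fq\subset PR'$ be a minimal prime of $\fb_hR'$. The map $R'_{PR'}\to R^\natural$ is faithfully flat, so some prime of $R^\natural$ of the same height lies over $\fq$. By Proposition \ref{model}, $\hgt\fq\ge h$.

Choose $s'\in R'\setminus PR'$ lying in all those minimal primes of the ideals $\fb_hR'$ that are not contained in $PR'$. There are finitely many of them. For every prime $\fq$ of $R'$ with $s'\notin\fq$ we then have
\begin{equation}\label{spread}
\delta(\fq\cap B)\le\hgt\fq,\qquad\text{with equality only if }\fq\subset PR'.
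\end{equation}
Indeed, put $h=\delta(\fq\cap B)$. Then $\fq$ contains a minimal prime of $\fb_hR'$, and this minimal prime lies in $PR'$ and has height at least $h$.

Since $R'/PR'=(R/P)[1/s]$, the element $s'$ defines a nonempty open subset of $V(P)\cap D(s)$. Let $Q$ be a point of it with $R_Q$ regular. Put $Q'=QR'$ and $S=R'_{Q'}$. The map $R_Q\to S$ is faithfully flat and induces an isomorphism on completions, so $S$ is regular.

By \eqref{spread} and Lemma \ref{tor}, the functor $S\otimes_B-$ is exact on $\mathcal H_f$. Every module in the construction of $N=\Psi(\cC(B))$ lies in $\mathcal H_f$. Hence
\begin{equation}\label{basechange}
S\otimes_RM\cong\Psi(\cC(S))\cong S\otimes_BN\cong S\otimes_B^{\mathbf L}N.
\end{equation}
If $Q\in\Ass M$, then $Q'S$ is associated to this module. Lemma \ref{tor} gives $\delta(Q'\cap B)=\hgt Q'$, and \eqref{spread} gives $Q=P$.
\end{proof}

Applying Lemma \ref{noeth} and Proposition \ref{zero} to $R\otimes\QQ$ proves Theorem \ref{A} for primes of residue characteristic zero. Here the prime $P$ given by Lemma \ref{noeth} is contained in a prime at which $R$ is regular, so $R_P$ is regular.

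\begin{proof}[Proof of Theorem \ref{C}]
By Noetherian induction, it suffices to prove constancy on a nonempty open subset of each $V(P)$. Keep the notation of the last proof, and put $y=Q'\cap B$. Self-duality of the Koszul complex and \eqref{basechange} give
\[
\mu^{\hgt Q-j}(Q,M)=\dim_{k(Q)}\Tor_j^R(k(Q),M)=\dim_{k(y)}\Tor_j^B(k(y),N).
\]
Let $W\subset\Spec B$ be the closure of the point $PR'\cap B$. The derived restriction of $N$ to the smooth locus of $W$ is bounded with holonomic cohomology. Its cohomology modules are therefore vector bundles on a dense open $W^\circ\subset W$ \cite[Chapter 3]{HTT}. So the right side is finite and constant for $y\in W^\circ$. This is a nonempty open condition on $Q$.
\end{proof}

\section{Positive residue characteristic}\label{s:p}

Let $R$ be any Noetherian ring and $M=\Psi(\cC(R))$.

Over a regular ring $A$ of characteristic $p$, the Frobenius pullback $F^*$ is exact and preserves the associated primes of finite modules \cite{HS}. We have $F^*\cC(A)\cong\cC(A)$ and $\cC(A)=\varinjlim_eF^{e*}\cK(A)$. Hence
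\begin{equation}\label{frob}
\Psi(\cC(A))=\varinjlim_eF^{e*}\Psi(\cK(A)).
\end{equation}
If $Q\in\Ass M$ and $R_Q$ is regular of positive characteristic, it follows that $Q$ belongs to the finite set $\Ass\Psi(\cK(R))$. This is the argument of \cite{HS,L97}.

It remains to treat the sets
\[
\cU_p=\{Q\ni p:\ R_Q\text{ is regular and }p\notin Q^2R_Q\}.
\]
Each $\cU_p$ is stable under generization inside $V(p)$, because $R_Q/pR_Q$ is regular for $Q\in\cU_p$.

For each $Q\in\cU_p$, use Cohen's structure theorem to fix a flat local map
\[
R_Q\to R^Q=W(k)[[x_1,\dots,x_n]]
\]
with $k$ perfect. Put $A^Q=R^Q/pR^Q$, and write $N^Q=N\otimes_RR^Q$ for an $R$-module $N$. Let $D^Q$ be the ring generated by $R^Q$ and the Taylor operators $\partial^\alpha/\alpha!$. Then $D^Q/pD^Q$ is the ring of differential operators of $A^Q$.

Let $N=\Psi(\cC(A^Q))$, for any $\Psi$ and any $f_i$. For a submodule $E\subset N$, write $F(E)$ for the image of $F^*E$ under $F^*N\cong N$. We use the following known fact.
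\begin{enumerate}
\item[(F1)] $N$ has finite length over $D^Q$, and $F$ takes $D^Q$-submodules to $D^Q$-submodules of the same length.
\end{enumerate}
Indeed, $N$ is an $F$-finite $F$-module by \eqref{frob}, so it has finite length \cite[\S5]{L97}. Moreover $F^*$ is an autoequivalence of the category of $D$-modules over $A^Q$, and $F^*N\cong N$ is $D$-linear \cite{ABL}. As in \cite{ABL}, this has the following consequence.
\begin{enumerate}
\item[(F2)] If $E\subset F(E)$, then $D^QE$ contains $F^e(E)$ for every $e$.
\end{enumerate}
In fact $D^QE\subset F(D^QE)$, and equality holds because the lengths agree.

\subsection{Only finitely many $p$ occur}
The next argument extends that of \cite{BBLSZ} to finite constructions.

\begin{proposition}\label{almostall}
For all but finitely many $p$, the set $\Ass M\cap\cU_p$ is empty.
\end{proposition}

\begin{proof}
We show by induction on the construction of $\Psi$ that, for all but finitely many $p$ and all $Q\in\cU_p$, the sequence
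\[
0\to\Psi(X)\xrightarrow{\,p\,}\Psi(X)\to\Psi(X/pX)\to0
\]
is exact both for $X=\cK(R^Q)$ and for $X=\cC(R^Q)$. Then $p$ is a nonzerodivisor on $M_Q$, as required.

The claim is clear for evaluations and direct sums. Suppose it holds for $\Psi_1$ and $\Psi_2$, and let $\Psi'$ and $\Psi''$ be the kernel and cokernel of a map $\Psi_1\to\Psi_2$. Exclude also the finitely many $p$ that are zerodivisors on the finite module $\Psi''(\cK(R))$. The snake lemma gives
\[
0\to\Psi'(X)\xrightarrow{p}\Psi'(X)\to\Psi'(X/pX)\xrightarrow{\partial}\Psi''(X)\xrightarrow{p}\Psi''(X)\to\Psi''(X/pX)\to0,
\]
and we must show $\partial=0$.

For $X=\cK(R^Q)$ this follows from the choice of $p$. Consequently the image of $\Psi'(\cC(R^Q))$ in $\Psi'(\cC(A^Q))$ is a $D^Q$-submodule containing the image of $\Psi'(\cK(A^Q))$. By \eqref{frob} and (F2), it is all of $\Psi'(\cC(A^Q))$. So $\partial=0$ for $X=\cC(R^Q)$ too.
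\end{proof}

\subsection{A fixed $p$}
Fix $p$, and write $\cU=\cU_p$ and $A=R/pR$. A \emph{differential module} is an $R$-module $N$ together with, for each $Q\in\cU$, a $D^Q$-module structure on $N^Q$ extending its $R^Q$-module structure. No compatibility between different $Q$ is required. Morphisms are $R$-linear maps that become $D^Q$-linear for every $Q$. This is an abelian category.

Call a differential module killed by $p$ \emph{good} if each of its differential subquotients has only finitely many associated primes in $\cU$. Among differential modules killed by $p$, the good ones are closed under submodules, quotients and extensions.

\begin{proposition}\label{good}
For every $g\in R$, the differential module $N=A_g$ is good.
\end{proposition}

\begin{proof}
In this proof we identify two submodules of $N$ if they have the same localization at every $Q\in\cU$. For $L\subset N$, let $F(L)$ be the submodule generated by the $p$-th powers of the elements of $L$. Then $F(L)^Q=F(L^Q)$. Let $\mathcal L$ be the set of differential submodules of $N$. It is closed under sums, finite intersections and $F$. We must show that $\Ass(N/L)\cap\cU$ is finite for each $L\in\mathcal L$.

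Call $L\in\mathcal L$ \emph{stable} if $F(L)=L$. Put $N_0=Ag^{-1}$, and for stable $L$ put $L_0=L\cap N_0$. Flatness of Frobenius at the points of $\cU$ gives $F^e(L_0)=L\cap F^e(N_0)$. So at these points $L$ is the increasing union of the $F^e(L_0)$, and $N/L$ is the increasing union of the $F^{e*}(N_0/L_0)$. Therefore, for stable $L$:
\begin{enumerate}
\item[(a)] $\Ass(N/L)\cap\cU$ is finite;
\item[(b)] the finite module $L_0$ generates $L^Q$ over $D^Q$ for every $Q\in\cU$, by (F2).
\end{enumerate}

Fix $P\in\cU$. For $L\in\mathcal L$, let $\ell(L)$ be the length of $L^P$ over $D^P$. Two nested members of $\mathcal L$ have the same length if and only if they agree at $P$. Since $0$ and $N$ are stable, Lemma \ref{noeth} reduces the proposition to the following claim.

\smallskip\noindent\emph{Claim. Let $N'\subset L\subset N''$ be members of $\mathcal L$, with $N'$ and $N''$ stable. Then $\Ass(N''/L)\cap\cU\cap D(s)$ is finite for some $s\notin P$.}\smallskip

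We use induction on $\ell(N'')-\ell(N')$. If there is a stable $N^*$ between $N'$ and $N''$ with $\ell(N')<\ell(N^*)<\ell(N'')$, apply the induction hypothesis to the two ends of
\[
0\to N^*/(L\cap N^*)\to N''/L\to N''/(L+N^*)\to0.
\]
So assume there is no such $N^*$. All submodules chosen below are members of $\mathcal L$ between $N'$ and $N''$.

Choose $L'$ with $(L\cap L')_P=N'_P$ and $\ell(L')$ maximal. We show that $(L+L')_P=N''_P$. Suppose not. Choose $T$ of minimal length subject to $\ell(T)>\ell(N')$, and put $T_\infty=\sum_{e\ge0}F^e(T)$. Then $F(T_\infty)\subset T_\infty$, and equality holds by (F1) applied at each $Q\in\cU$. So $T_\infty$ is stable, and our assumption gives $(T_\infty)_P=N''_P$.

Hence some $F^e(T)_P$ is not contained in $(L+L')_P$. Since $\ell(F^e(T))=\ell(T)$, minimality gives $(F^e(T)\cap(L+L'))_P=N'_P$. At $P$, the sum of $L$, $L'$ and $F^e(T)$ is therefore direct modulo $N'$. Then $L'+F^e(T)$ contradicts the maximality of $L'$. This proves $(L+L')_P=N''_P$.

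Choose $s\notin P$ with $sN''_0\subset L+L'$. By (b), $(L+L')_Q=N''_Q$ for all $Q\in\cU\cap D(s)$. By (a), the module $(L\cap L')/N'$ has finitely many associated primes in $\cU$. None of them is contained in $P$, so we may assume that $s$ lies in all of them. Since $\cU$ is stable under generization in $V(p)$, this module then vanishes at every $Q\in\cU\cap D(s)$. At these primes
\[
(N''/L)_Q\cong(L'/N')_Q\subset(N/N')_Q,
\]
and the claim follows from (a).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{A}]
By Proposition \ref{almostall}, it remains to show that $\Ass M\cap\cU_p$ is finite for each $p$. Write $N[p]$ for the kernel of $p$ on $N$. Consider the class of differential modules $N$ for which both $N[p]$ and $N/pN$ are good.

This class contains every $R_g$, by Proposition \ref{good} and because $R_g[p]$ vanishes at the points of $\cU_p$. It is closed under finite direct sums. Let $N_1\to N_2$ be a morphism between members of the class, with kernel $K$, image $I$ and cokernel $C$. The modules $K[p]$ and $I[p]$ are submodules of good modules, and $I/pI$ and $C/pC$ are quotients of good modules. The exact sequences
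\[
I[p]\to K/pK\to N_1/pN_1,\qquad N_2[p]\to C[p]\to I/pI
\]
show that $K/pK$ and $C[p]$ are good too. So the class is closed under kernels and cokernels, and it contains $M=\Psi(\cC(R))$. Therefore
\[
\Ass M\cap\cU_p=\Ass M[p]\cap\cU_p
\]
is finite.
\end{proof}

\end{document}
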